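\documentclass[reqno,12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{Result}{\textbf{Main Result}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ttt}{\mathbf{t}}
\newcommand{\bb}{\mathbf{b}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\co}{co}

\title[Global propagation of singularities]{Global propagation of singularities for Tonelli Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every Tonelli Hamiltonian of class $C^2$, each solution of the generalized gradient flow of a weak KAM solution that starts at a cut point is singular at all positive times. This settles a conjecture of Cannarsa, Cheng, Hong and Wei. The proof also applies to time-dependent, contact and Finsler equations. The same statement for arbitrary generalized characteristics is true on surfaces and false in every dimension at least three. We also show that, from dimension four on, the generalized gradient flow of a smooth Tonelli Hamiltonian can branch.
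\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the question whether a singularity of a viscosity solution can disappear along the generalized gradient flow when the Hamiltonian is not quadratic in the momentum.

Let $M$ be a connected closed manifold and $H\colon T^*M\to\R$ a Tonelli Hamiltonian: $H$ is of class $C^2$, superlinear in $p$, and $H_{pp}>0$. Let $L$ be its Lagrangian, $c$ its critical value, and $u$ a weak KAM solution, that is, a viscosity solution of
\begin{equation}\label{eq:HJ}
H(x,Du)=c .
\end{equation}
We write $\Sing(u)$ for the set where $u$ is not differentiable. A curve $\xi$ is \emph{calibrated} if $u(\xi(b))-u(\xi(a))=\int_a^b(L(\xi,\dot\xi)+c)$ for all $a<b$ in its domain. The \emph{cut locus} $\Cut(u)$ consists of the points from which no calibrated curve starts. It contains $\Sing(u)$. Set
\[
p^\#(x)=\operatorname*{arg\,min}_{p\in D^+u(x)}H(x,p),\qquad E(x)=c-H(x,p^\#(x)).
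\]
The \emph{energy defect} $E$ is nonnegative, and positive exactly on $\Sing(u)$. The \emph{generalized gradient flow} is the equation
\begin{equation}\label{eq:SC}
\dot\gamma(t)=H_p\bigl(\gamma(t),p^\#(\gamma(t))\bigr)\quad\text{a.e.}
\end{equation}
Its Lipschitz solutions, also called strict singular characteristics, exist from every point and for all times \cite{KS,CCHW}. They are particular \emph{generalized characteristics} in the sense of Albano and Cannarsa \cite{AC}, which are the Lipschitz solutions of
\begin{equation}\label{eq:GC}
\dot\gamma(t)\in\co H_p\bigl(\gamma(t),D^+u(\gamma(t))\bigr)\quad\text{a.e.}
\end{equation}

Propagation of singularities for a short time goes back to \cite{AC,Yu,CY}. Invariance of $\Sing(u)$ under \eqref{eq:SC} for all times was proved for distance functions in \cite{ACNS}, and for various Hamiltonians quadratic in $p$ in \cite{CMS,Albano,ACCM}. Cannarsa, Cheng, Hong and Wei \cite{magnetic} proved it for magnetic mechanical systems. They observed that their method does not cover Finsler metrics, and they conjectured the result for all Tonelli Hamiltonians.

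For general $H$, the closest results are those of Cannarsa, Cheng, Hong and Wang \cite{CCHW}. They showed that $\Cut(u)$ is invariant under \eqref{eq:GC} (see \cite{touching} for the evolutionary equation). They also showed that, along a solution of \eqref{eq:SC} issued from a cut point, the singular times have positive measure in every interval, and that for some such solution they contain a dense open set. The intrinsic characteristics of \cite{CC17,CCF,CCS} do propagate singularities globally, but they need not solve \eqref{eq:SC}. A study of strict singular characteristics for contact equations, including global propagation, is announced in \cite{CCS}.

Our first result proves the conjecture.

\begin{Result}\label{res:1}
Let $H$ be a Tonelli Hamiltonian, $u$ a weak KAM solution of \eqref{eq:HJ}, and $\gamma\colon[0,+\infty)\to M$ any solution of \eqref{eq:SC}.
\begin{enumerate}
\item If $\gamma(0)\in\Cut(u)$, then $\gamma(t)\in\Sing(u)$ for all $t>0$. In particular, $\Sing(u)$ is invariant.
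\item If $H_{pp}$ is locally Lipschitz, there is $C=C(H,u)$ such that
\[
E(\gamma(t))\ge e^{-Ct}E(\gamma(0))\qquad\text{for all }t\ge0 .
\]
\end{enumerate}
\end{Result}

The time $t=0$ must be excluded in (1), since $u$ may be differentiable at a cut point. We deduce the result from a local statement, Theorem \ref{thm:main}, which allows $H$ to depend on $t$ and $u$ and includes the Finsler eikonal equation.

The idea of bounding the energy defect from below comes from \cite{ACNS,CMS,magnetic}, and a related monotonicity appears in Lieutier's work on the medial axis \cite{Lieutier}. The proof in \cite{magnetic} estimates the flow of a mollification of $u$, and then uses uniqueness for \eqref{eq:SC} to identify the limit curve. We work on the given curve instead, in three steps.
\begin{itemize}
\item[--] We write $p^\#$ as a convex combination of reachable gradients, and bound $u$ from above by one classical solution for each of them.
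\item[--] Averaging these barriers along $\gamma$ shows that $E\circ\gamma$ is at most its own forward mean, up to a small error.
\item[--] A function with this property cannot pass from a positive value to zero.
\end{itemize}

It is natural to ask whether $\Sing(u)$, like $\Cut(u)$, is invariant under all generalized characteristics. The answer depends on the dimension.

\begin{Result}\label{res:2}
If $\dim M\le2$, Main Result \ref{res:1}\,(1) holds for every solution of \eqref{eq:GC}. For each $n\ge3$ there are a $C^\infty$ Tonelli Hamiltonian on an $n$-torus, a weak KAM solution $u$, and a solution $\gamma\colon[0,t_*]\to M$ of \eqref{eq:GC} such that $\gamma(t)\in\Sing(u)$ for $0\le t<t_*$, while $u$ is differentiable at $\gamma(t_*)$.
\end{Result}

Uniqueness is known to fail for \eqref{eq:GC} \cite{CY,Stromberg}. For \eqref{eq:SC} it holds when $H$ is quadratic in $p$, and in the plane away from critical points \cite{CC21}. The general question is discussed in \cite{KS} and listed as open in \cite{survey}. We answer it in the negative, so an appeal to uniqueness cannot prove Main Result \ref{res:1} in general.

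\begin{Result}\label{res:3}
For each $n\ge4$ there are a $C^\infty$ Tonelli Hamiltonian on an $n$-torus and a weak KAM solution for which \eqref{eq:SC} has two distinct solutions with the same initial point.
\end{Result}

We do not know whether uniqueness holds in dimension three.

Section \ref{sec:pre} fixes the background material. Section \ref{sec:gps} proves Main Result \ref{res:1} and the positive part of Main Result \ref{res:2}. The two counterexamples are constructed in Section \ref{sec:ex}.

\section{Preliminaries}\label{sec:pre}

Semiconcavity is always understood with linear modulus. We use the following facts from \cite{CS}. If $u$ is locally semiconcave, then $D^+u(z)$ is nonempty, compact and convex, and it is upper semicontinuous in $z$. It is a singleton exactly when $u$ is differentiable at $z$. It is the convex hull of the set $D^*u(z)$ of reachable gradients, that is, of limits of $Du(z_k)$ with $z_k\to z$. Locally,
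\begin{equation}\label{eq:sc}
u(z')\le u(z)+P\cdot(z'-z)+C_0|z'-z|^2\qquad(P\in D^+u(z)).
\end{equation}
For a convex Hamiltonian, a locally semiconcave function is a viscosity solution if and only if it satisfies the equation wherever it is differentiable.

From weak KAM theory \cite{Fathi,CS} we recall that $c$ is the only constant for which \eqref{eq:HJ} has a viscosity solution, and that solutions are semiconcave. Each $p\in D^*u(x)$ is the terminal momentum of a calibrated curve $(-\infty,0]\to M$ ending at $x$, which is the projection of a Hamiltonian orbit.

\begin{Lem}\label{lem:chain}
Let $u$ be locally semiconcave and $\zeta$ a Lipschitz curve. For a.e.\ $t$ we have $(u\circ\zeta)'(t)=P\cdot\dot\zeta(t)$ for all $P\in D^+u(\zeta(t))$.
\end{Lem}

\begin{proof}
At a time $t$ where $\zeta$ and $u\circ\zeta$ are differentiable, use \eqref{eq:sc} with $z=\zeta(t)$, $z'=\zeta(t\pm s)$, and let $s\downarrow0$.
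\end{proof}

\begin{Lem}\label{lem:ext}
Let $F(a,p)$ be of class $C^k$, $2\le k\le\infty$, near $(a_0,p_0)$, with $F_{pp}(a_0,p_0)>0$. Then $F$ agrees near this point with a globally defined $C^k$ function whose Hessian in $p$ is bounded and uniformly positive definite.
\end{Lem}

\begin{proof}
Let $Q$ be the second order Taylor polynomial of $F$, and let $\chi_r$ be a standard cutoff at scale $r$ around $(a_0,p_0)$. Then $\chi_r(F-Q)\to0$ in $C^2$ as $r\to0$. Take $Q+\chi_r(F-Q)$ with $r$ small.
\end{proof}

\section{Global propagation of singularities}\label{sec:gps}

Let $\Omega\subset\R\times\R^n$ be open, and let $u$ be a locally semiconcave viscosity solution of
\begin{equation}\label{eq:evol}
u_t+H(t,x,u,D_xu)=0\quad\text{in }\Omega .
\end{equation}
We assume:
\begin{enumerate}
\item[(H1)] $H$ is continuous, strictly convex and differentiable in $p$, and $H_p$ is continuous;
\item[(H2)] for every $z\notin\Sing(u)$, $H$ is of class $C^2$ with $H_{pp}>0$ near the point $(z,u(z),D_xu(z))$.
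\end{enumerate}
For $z=(t,x)$ we abbreviate $H(z,u(z),p)$ to $H[z,p]$, and likewise for derivatives of $H$. Put
\[
E(z)=-\min\{q+H[z,p]:(q,p)\in D^+u(z)\}.
\]
By strict convexity the minimizer $(q^\#,p^\#)(z)$ is unique. The function $E$ is locally bounded and upper semicontinuous. Since $q+H[z,p]=0$ on $D^*u(z)$, we have $E\ge0$. Distinct reachable gradients have distinct components $p$, so $E>0$ exactly on $\Sing(u)$.

We fix a Lipschitz curve $\gamma\colon[a,b]\to\R^n$ with $z(t)=(t,\gamma(t))\in\Omega$ and
\[
\dot\gamma(t)=H_p[z(t),p^\#(z(t))]\quad\text{a.e.},
\]
and we set $f(t)=E(z(t))$.

\subsection{A mean value inequality}

Inequality \eqref{eq:EDI} below is a form of the energy dissipation inequality of \cite{CCHW}.

\begin{Lem}\label{lem:EDI}
For a.e.\ $t$ and all $p\in\R^n$,
\begin{equation}\label{eq:EDI}
\frac{d}{dt}u(z(t))\ge p\cdot\dot\gamma(t)-H[z(t),p]-f(t).
\end{equation}
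Moreover, $\liminf_{s\downarrow0}\frac1s\int_t^{t+s}f\ge f(t)$ for every $t\in[a,b)$.
\end{Lem}

\begin{proof}
By Lemma \ref{lem:chain}, \eqref{eq:EDI} holds with equality for $p=p^\#(z(t))$. This $p$ maximizes the right-hand side, because $\dot\gamma=H_p[z,p^\#]$.

Now fix $t$ and let $(q,p)=(q^\#,p^\#)(z(t))$. Integrating \eqref{eq:EDI} over $[t,t+s]$ and comparing with \eqref{eq:sc}, we get
\[
qs\ge-sH[z(t),p]-\int_t^{t+s}f-o(s).
\]
This is the second assertion.
\end{proof}

In the next two statements we suppose that $H\in C^2$ and $H_{pp}>0$ everywhere. Constants depend only on $H$, $u$ and a compact set $\mathcal K\subset\Omega$ containing $z([a,b])$.

\begin{Lem}\label{lem:barrier}
There are $s_0,\rho,C>0$ with the following property. For $z_0=(t_0,x_0)\in\mathcal K$ and $(q,p)\in D^+u(z_0)$, equation \eqref{eq:evol} has a classical solution $\psi^p$ on $[t_0,t_0+s_0]\times B(x_0,\rho)$ with $\psi^p\ge u$ and $\psi^p(z_0)=u(z_0)$. For any two such momenta $p,p'$,
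\begin{align}
|D_x\psi^p(t,x)-p|&\le C(t-t_0+|x-x_0|),\label{eq:b1}\\
|D_x\psi^p(t,x)-D_x\psi^{p'}(t,x)-(p-p')|&\le C(t-t_0)|p-p'|.\label{eq:b2}
\end{align}
The constant $s_0$ may be decreased at will.
\end{Lem}

\begin{proof}
Let $R$ bound the supergradients of $u$ on $\mathcal K$, and choose $\rho$ and $C_0$ so that \eqref{eq:sc} holds within distance $2\rho$ of $z_0$. For $|p|\le R$ put
\[
\psi_0^p(y)=u(z_0)+p\cdot(y-x_0)+C_0|y-x_0|^2 .
\]
For $|y-x_0|<2\rho$ solve the characteristic system
\[
\dot X=H_p,\qquad\dot P=-H_x-H_uP,\qquad\dot U=P\cdot H_p-H
\]
with data $(y,D\psi_0^p(y),\psi_0^p(y))$ at time $t_0$. The vector field is $C^1$, so the differential of its flow is $I+O(\tau)$, where $\tau=t-t_0$. Hence
\[
\partial_yX=I+O(\tau),\quad\partial_pX=O(\tau),\quad\partial_yP=O(1),\quad\partial_pP=I+O(\tau).
\]
For $\tau\le s_0$ small, $y\mapsto X$ is a diffeomorphism whose image contains $B(x_0,\rho)$. The method of characteristics gives a classical solution with $\psi^p(t,X)=U$ and $D_x\psi^p(t,X)=P$, and \eqref{eq:b1} follows. The inverse map $y(t,x,p)$ satisfies $\partial_py=O(\tau)$. Therefore $\partial_pD_x\psi^p=I+O(\tau)$, which gives \eqref{eq:b2}.

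Let $(q,p)\in D^+u(z_0)$ and $w(t)=u(t,X(t))-U(t)$. Then $w(t_0)\le0$ by \eqref{eq:sc}. Apply Lemma \ref{lem:chain} with a reachable gradient $(\tilde q,\tilde p)$ of $u$ at $(t,X(t))$. By convexity, for a.e.\ $t$,
\begin{align*}
\dot w&=-H(t,X,u,\tilde p)+(\tilde p-P)\cdot H_p(t,X,U,P)+H(t,X,U,P)\\
&\le H(t,X,U,\tilde p)-H(t,X,u,\tilde p)\le C|w| .
\end{align*}
Thus $w\le0$, that is, $u\le\psi^p$.
\end{proof}

\begin{Pro}\label{pro:mean}
There are $s_0,C>0$ and a nondecreasing function $\omega$ with $\omega(0+)=0$ such that, for $a\le t_0<t_0+s\le b$ and $s\le s_0$,
\begin{equation}\label{eq:mean}
\frac1s\int_{t_0}^{t_0+s}f\ \ge\ f(t_0)-\min\Bigl\{\omega(s)f(t_0),\ Cs\sqrt{f(t_0)}\Bigr\}.
\end{equation}
If $H_{pp}$ is locally Lipschitz, one can take $\omega(s)=Cs$.
\end{Pro}

\begin{proof}
Write $(q^\#,p^\#)(z(t_0))=\sum_i\lambda_i(q_i,p_i)$ as a finite convex combination of reachable gradients. Let $\psi_i=\psi^{p_i}$ be the barriers at $z(t_0)$, with $s_0$ so small that $\gamma$ stays in their domain. Define
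\[
P_i(t)=D_x\psi_i(z(t)),\qquad\bar P=\sum_i\lambda_iP_i,\qquad\delta_i=P_i-\bar P,
\]
\[
w(t)=\sum_i\lambda_i(\psi_i-u)(z(t)),\qquad J(t)=\sum_i\lambda_iH[z(t),P_i(t)]-H[z(t),\bar P(t)].
\]
Then $w\ge0$, $w(t_0)=0$ and $J\ge0$. Since $q_i=-H[z(t_0),p_i]$, we have $J(t_0)=f(t_0)$.

Each $\psi_i$ solves \eqref{eq:evol} and lies above $u$, so
\[
\frac d{dt}\psi_i(z)\le P_i\cdot\dot\gamma-H[z,P_i]+C(\psi_i-u)(z).
\]
Average over $i$ and subtract \eqref{eq:EDI} with $p=\bar P(t)$. The terms in $\dot\gamma$ cancel, leaving $\dot w\le f-J+Cw$. As $w(t_0+s)\ge0$, we obtain
\begin{equation}\label{eq:fJ}
\int_{t_0}^{t_0+s}f\ge e^{-Cs}\int_{t_0}^{t_0+s}J .
\end{equation}

It remains to compare $J(t)$ with $J(t_0)$. Because $\sum_i\lambda_i\delta_i=0$,
\begin{align}
J&=\sum_i\lambda_i\int_0^1(1-\theta)\,H_{pp}[z,\bar P+\theta\delta_i]\,\delta_i\cdot\delta_i\,d\theta\label{eq:J2}\\
&=\sum_i\lambda_i\int_0^1\bigl(H_p[z,\bar P+\theta\delta_i]-H_p[z,\bar P]\bigr)\cdot\delta_i\,d\theta .\label{eq:J1}
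\end{align}
Let $\sigma^2=\sum_i\lambda_i|\delta_i(t_0)|^2$ and $\tau=t-t_0$. By \eqref{eq:J2}, $\sigma^2\le Cf(t_0)$. By \eqref{eq:b2},
\[
|\delta_i(t)-\delta_i(t_0)|\le C\tau\sum_j\lambda_j|p_i-p_j|\le C\tau(|\delta_i(t_0)|+\sigma),
\]
so that $\sum_i\lambda_i|\delta_i(t)-\delta_i(t_0)|^2\le C\tau^2\sigma^2$. By \eqref{eq:b1}, all arguments of $H_p$ and $H_{pp}$ in \eqref{eq:J2} and \eqref{eq:J1} move by $O(\tau)$.

Let $\omega_0$ be a modulus of continuity of $H_{pp}$ on the relevant compact set. Then \eqref{eq:J2} gives
\[
|J(t)-J(t_0)|\le C(\tau+\omega_0(C\tau))\sigma^2 .
\]
Since $H_p$ is locally Lipschitz, \eqref{eq:J1} gives $|J(t)-J(t_0)|\le C\tau\sigma$. Inserting these bounds in \eqref{eq:fJ}, and recalling that $f$ is bounded, we obtain \eqref{eq:mean}.
\end{proof}

\subsection{Persistence of singularities}

\begin{Lem}\label{lem:real}
Let $f,g\colon[a,b]\to\R$ be bounded, with $f$ upper semicontinuous and $g$ measurable. Suppose that $\frac1s\int_t^{t+s}f\ge f(t)-sg(t)$ whenever $a\le t<t+s\le b$ and $s\le s_0$. Then
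\[
f(t_1)\le f(t_2)+2\int_{t_1}^{t_2}g\qquad(a\le t_1<t_2\le b).
\]
\end{Lem}

\begin{proof}
Multiply the hypothesis by $\phi(t)/s$, where $0\le\phi\in C_c^\infty(a,b)$, integrate, and let $s\to0$. We get $-\frac12\int f\phi'\ge-\int g\phi$. So $G=f+2\int_a^{\cdot}g$ has a nonnegative distributional derivative, and for small $s$
\[
\frac1s\int_{t_1}^{t_1+s}G\le\frac1s\int_{t_2-s}^{t_2}G .
\]
As $s\to0$, the lower limit of the left side is at least $G(t_1)$ by the hypothesis. The upper limit of the right side is at most $G(t_2)$ by upper semicontinuity.
\end{proof}

\begin{The}\label{thm:main}
Assume {\rm(H1)} and {\rm(H2)}.
\begin{enumerate}
\item If $u$ is differentiable at $z(b)$, then it is differentiable at $z(t)$ for every $t\in[a,b]$.
\item If $H\in C^2$ and $H_{pp}$ is positive definite and locally Lipschitz, then $e^{Ct}f(t)$ is nondecreasing, where $C$ depends only on $H$, $u$ and $\mathcal K$.
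\end{enumerate}
\end{The}

\begin{proof}
(1) We have $f(b)=0$, and we first show that $f$ vanishes near $b$. By upper semicontinuity of $D^+u$, only the values of $H$ near $(z(b),u(z(b)),D_xu(z(b)))$ matter for this. By (H2) and Lemma \ref{lem:ext}, after shrinking $\Omega$ and $[a,b]$ we may suppose that $H\in C^2$ and $H_{pp}>0$ everywhere.

The second bound in \eqref{eq:mean} and Lemma \ref{lem:real} give $f(t)\le2C\int_t^b\sqrt f$. Hence $m=\sup_{[t,b]}f$ satisfies $m\le2C(b-t)\sqrt m$. Therefore
\begin{equation}\label{eq:cubic}
F(t):=\int_t^bf=O\bigl((b-t)^3\bigr).
\end{equation}
For $t$ near $b$, the first bound in \eqref{eq:mean} with $s=b-t$ gives
\begin{equation}\label{eq:half}
(b-t)f(t)\le2F(t).
\end{equation}
It follows that
\[
\frac d{dt}\,\frac{F(t)}{(b-t)^2}=\frac{2F(t)-(b-t)f(t)}{(b-t)^3}\ge0\quad\text{a.e. near }b .
\]
So $F(t)/(b-t)^2$ is nonnegative and nondecreasing, and by \eqref{eq:cubic} it tends to $0$ at $b$. Thus $F=0$ near $b$, and $f=0$ near $b$ by \eqref{eq:half}.

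Return to the original interval and let $t_1=\inf\{t:f=0\text{ on }[t,b]\}$. Then $t_1<b$, and $f(t_1)=0$ by Lemma \ref{lem:EDI}. If $t_1>a$, the argument above applied to $[a,t_1]$ contradicts the definition of $t_1$. Hence $f\equiv0$.

(2) Proposition \ref{pro:mean} and Lemma \ref{lem:real} give $f(t_1)\le f(t_2)+2C\int_{t_1}^{t_2}f$. Gronwall's inequality, applied backward from $t_2$, yields $f(t_1)\le e^{2C(t_2-t_1)}f(t_2)$.
\end{proof}

\begin{proof}[Proof of Main Result \ref{res:1}]
In each chart of a finite atlas, $u$ is a time-independent solution of \eqref{eq:evol} for the Hamiltonian $H-c$, and the two definitions of $E$ agree. We subdivide $\gamma$ into arcs lying in single charts and apply Theorem \ref{thm:main} to each arc. This gives (2).

It also shows that, if $u$ is differentiable at $\gamma(t)$ for some $t>0$, then $u$ is differentiable along $\gamma|_{[0,t]}$. On this interval $\dot\gamma=H_p(\gamma,Du(\gamma))$ and $(u\circ\gamma)'=L(\gamma,\dot\gamma)+c$. So $\gamma|_{[0,t]}$ is calibrated and $\gamma(0)\notin\Cut(u)$. This proves (1).
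\end{proof}

\begin{Cor}
Let $F$ be a smooth strongly convex Finsler metric with dual norm $F^*$. Let $u$ be a locally semiconcave viscosity solution of $F^*(x,Du)=1$ on an open set. Then $\Sing(u)$ is invariant under every solution of \eqref{eq:SC} for $H=\frac12(F^*)^2$.
\end{Cor}

\begin{proof}
The Hamiltonian $H-\frac12$ satisfies (H1). It satisfies (H2) because $Du\ne0$ wherever $Du$ exists. Apply Theorem \ref{thm:main}\,(1) in charts.
\end{proof}

\subsection{Generalized characteristics on surfaces}

We return to \eqref{eq:HJ} and use the following result \cite[Main Result 4]{CCHW}: a solution of \eqref{eq:GC} that starts in $\Cut(u)$ remains in $\Cut(u)$. The next proof is modelled on Dafermos' use of extremal backward characteristics \cite{Dafermos}.

\begin{Pro}\label{pro:2D}
Let $\dim M\le2$, and let $\gamma$ solve \eqref{eq:GC} with $\gamma(0)\in\Cut(u)$. Then $\gamma(t)\in\Sing(u)$ for all $t>0$.
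\end{Pro}

\begin{proof}
Suppose $u$ is differentiable at $x=\gamma(t_*)$, where $t_*>0$, and put $v=H_p(x,Du(x))$. If $v=0$, the constant curve at $x$ is calibrated, which contradicts $x\in\Cut(u)$. So we may choose coordinates in which $v$ is the first unit vector. Near $x$, all velocities allowed by \eqref{eq:GC} are close to $v$.

On no interval $(t,t_*)$ can $u$ be differentiable at $\gamma(s)$ for a.e.\ $s$, for then $\gamma$ would be calibrated there. Hence there are times $t_k\uparrow t_*$ at which $\gamma(t_k)\in\Sing(u)$ and both \eqref{eq:GC} and the identity of Lemma \ref{lem:chain} hold. The nonzero vector $\dot\gamma(t_k)$ then annihilates all differences of elements of $D^+u(\gamma(t_k))$. This is impossible in dimension one.

In dimension two, $D^+u(\gamma(t_k))$ must be a segment. Its endpoints $p_k^\pm$ are reachable, so they lie on $\{H=c\}$. By strict convexity,
\[
(p_k^+-p_k^-)\cdot H_p(\gamma(t_k),p_k^-)<0=(p_k^+-p_k^-)\cdot\dot\gamma(t_k)<(p_k^+-p_k^-)\cdot H_p(\gamma(t_k),p_k^+).
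\]
So the calibrated curves $\xi_k^\pm$ with terminal momenta $p_k^\pm$ reach $\gamma(t_k)$ transversally to $\gamma$ and from opposite sides.

Fix $t_0<t_*$ close to $t_*$, and let $\ell$ be the vertical line through $\gamma(t_0)$. Between $\ell$ and $\gamma(t_k)$, the curves $\gamma$ and $\xi_k^\pm$ are graphs over the first axis. Before its endpoint, $\xi_k^\pm$ contains no cut point, so it does not meet $\gamma$. Hence $\xi_k^+$ and $\xi_k^-$ cross $\ell$ on opposite sides of $\gamma(t_0)$. Since $p_k^\pm\to Du(x)$, both curves converge to the calibrated curve ending at $x$. That curve therefore passes through $\gamma(t_0)\neq x$, which contradicts $\gamma(t_0)\in\Cut(u)$.
\end{proof}

\section{Two counterexamples}\label{sec:ex}

Both examples are concave functions given by a Hopf formula. The next lemma turns them into weak KAM solutions.

\begin{Lem}\label{lem:torus}
Let $K\in C^\infty(\R^n)$ be superlinear, with $D^2K>0$ and $\min K<0$. Let $S=\{K=0\}$, $\varphi\in C^\infty(S)$, and
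\begin{equation}\label{eq:Hopf}
U(X)=\min_{P\in S}\{\varphi(P)+P\cdot X\}.
\end{equation}
Every minimizer belongs to $D^+U(X)$, and $U$ is differentiable at $X$ if the minimizer is unique. For every ball $B$ there are a flat torus containing $B$, a smooth function $W$ on it that vanishes on $B$, and a weak KAM solution $u$ for $H(x,p)=K(p)+W(x)$ with $c=0$ and $u=U$ on $B$.
\end{Lem}

\begin{proof}
The first assertions are standard \cite[\S3.4]{CS}. In particular $U$ is concave, and $K(DU)=0$ wherever $DU$ exists.

The hypersurface $S$ is compact and has positive curvature. So each function $P\mapsto P\cdot X/|X|$ has a unique and nondegenerate minimum on $S$. This persists, uniformly in $X/|X|$, under the perturbation $\varphi/|X|$ when $|X|$ is large. Hence $U$ is smooth outside a closed ball $B'\supset B$.

Let $u=\chi U$, where $\chi\in C_c^\infty$ equals $1$ near $B'$, and regard $u$ as a function on a large torus. Set $W=-K(Du)$ outside $B'$ and $W=0$ on $B'$. Then $W$ vanishes near $B'$, so it is smooth. The function $u$ is semiconcave and satisfies $H(x,Du)=0$ wherever it is differentiable. It is therefore a viscosity solution, and $c=0$.
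\end{proof}

An example on one torus gives examples in all higher dimensions: multiply by a flat torus, add $\frac12|p'|^2$ to $H$, and let $u$ be independent of the new variables. It thus suffices to take $n=3$ in Main Result \ref{res:2} and $n=4$ in Main Result \ref{res:3}.

\subsection{A generalized characteristic that leaves the singular set}

Let $\chi_0\in C_c^\infty(\R^3)$ equal $1$ on $\{|P|\le2\}$, and put
\[
K(P)=\tfrac12(|P|^2-1)A(P),\qquad A(P)=1+\delta\chi_0(P)P_2 .
\]
We fix $\delta>0$ so small that $A>0$ and $D^2K>0$. Then $S=\Sph$.

\begin{The}\label{thm:GC}
There are $\varphi\in C^\infty(\Sph)$ and a Lipschitz curve $\gamma\colon[0,t_*]\to\R^3$ with the following properties, where $U$ is given by \eqref{eq:Hopf}. We have $\dot\gamma\in\co DK(D^+U(\gamma))$ a.e., and $\gamma(t)\in\Sing(U)$ for $t<t_*$, while $U$ is differentiable at $\gamma(t_*)$.
\end{The}

The superdifferential along $\gamma$ will contain a chord of $\Sph$. The convex hull permits a small deviation of the velocity, and we use it to shrink the chord while it spirals towards the pole $e_3$.

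\begin{proof}
\emph{Step 1: a family of caps.} For $\theta\ge\theta_0$, with $\theta_0$ large, let
\[
\nn(\theta)=\bigl(\theta^{-1/2}\cos\theta,\ \theta^{-1/2}\sin\theta,\ \sqrt{1-1/\theta}\,\bigr),\qquad\ttt=\nn'/|\nn'|,\qquad\bb=\nn\times\ttt .
\]
Then $|\nn'|\sim|\nn''|\sim\theta^{-1/2}$ and $\ttt_2=\cos\theta+O(1/\theta)$. Let $\kappa=\delta/4$ and $G(s)=\frac12(s+s^2)-\frac18$, so that $G(s)\le s_+-\frac18$ on $[-1,1]$. Define
\[
h(\theta)=\exp\Bigl(-\kappa\int_0^\theta\tau^{-1/2}G(\cos\tau)\,d\tau\Bigr).
\]
The mean of $G(\cos\tau)$ is $\frac18$. Hence $h=\exp(-\frac\kappa4\sqrt\theta+O(1))$, and $h',h''=O(h)$. Put
\[
a=1-h,\qquad w=\kappa h\,(\ttt_2)_+,\qquad r=\sqrt{1-a^2-w^2}\sim\sqrt{2h},
\]
\[
P^0=a\nn+w\ttt,\qquad P^\pm=P^0\pm r\bb\in\Sph .
\]
For $P\in\Sph$ let
\[
\Phi(P,\theta)=P\cdot\nn(\theta)-a(\theta)=h(\theta)-\tfrac12|P-\nn(\theta)|^2 .
\]
We claim that, if $\theta_0$ is large enough, then for $\theta\ge\theta_0$:
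\begin{enumerate}
\item[(i)] $\Phi(e_3,\theta)<0$;
\item[(ii)] $\Phi(P^\pm(\theta),\theta)=0$ and $(\partial_\theta\Phi)(P^\pm(\theta),\theta)>0$;
\item[(iii)] $\Phi(P^\pm(\theta),\tau)<0$ for $\theta_0\le\tau<\theta$;
\item[(iv)] $v(\theta)\nn(\theta)\in\co\{DK(P^+),DK(P^-),DK(P^0)\}$ for a measurable function $v$ with values in $[\frac12,2]$.
\end{enumerate}
Property (i) holds because $|e_3-\nn|\ge\theta^{-1/2}$. In (ii) the derivative equals
\[
w|\nn'|+h'=\kappa h\theta^{-1/2}\bigl((\cos\theta)_+-G(\cos\theta)+o(1)\bigr)>0 .
\]

For (iii), let $P=P^\pm(\theta)$. If $\theta-\frac12\le\tau\le\theta$, then $|P-\nn(\tau)|\le(\frac12+o(1))\theta^{-1/2}$, and
\[
\partial_\tau^2\Phi(P,\tau)=h''-|\nn'|^2+(P-\nn)\cdot\nn''\le-(\tfrac12-o(1))\theta^{-1}<0 .
\]
So (iii) follows from (ii) in this range. If $\tau\le\theta-\frac12$, then $|\nn(\theta)-\nn(\tau)|\ge c_0\tau^{-3/2}$ for an absolute constant $c_0>0$. To see this, project to the horizontal plane, and compare the polar angles when $\theta-\tau\le\pi$ and the radii otherwise. This lower bound exceeds $\sqrt{2h(\tau)}+\sqrt{2h(\theta)}$, which proves (iii).

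For (iv), note that $DK(P^\pm)=A(P^\pm)P^\pm$ and
\[
DK(P^0)=A(P^0)(P^0-\beta e_2),\qquad\beta=\frac{\delta r^2}{2A(P^0)}\sim\delta h .
\]
Let $m=\kappa h/\beta$ if $\ttt_2>0$, and $m=0$ otherwise. Then $0\le m\le\frac12$ and $m\beta\ttt_2=w$, so
\[
\bigl[(1-m)P^0+m\beta\bb_2\bb\bigr]+m(P^0-\beta e_2)=(a-m\beta\nn_2)\,\nn .
\]
Since $\beta=O(r^2)$, the bracket is a nonnegative combination of $P^+$ and $P^-$ with total weight $1-m$. The three values of $A$ and the factor $a-m\beta\nn_2$ tend to $1$, and (iv) follows.

\emph{Step 2: a weight.} Let $O$ be the set of $P\in\Sph$ such that $\Phi(P,\cdot)$ is negative on some interval $[\theta_0,\vartheta)$, $\vartheta>\theta_0$, and vanishes at $\vartheta$ with positive derivative. By the implicit function theorem, $O$ is open and $\vartheta=\vartheta(P)$ is smooth on $O$.

Let $\theta_1=\theta_0+1$ and $\Gamma=\{P^\pm(\theta):\theta\ge\theta_1\}$. By (i)--(iii), $\Gamma\subset O\subset\Sph\setminus\{e_3\}$ and $\vartheta(P^\pm(\theta))=\theta$. The set $\Gamma$ is closed in $\Sph\setminus\{e_3\}$. Choose a smooth function $\chi\colon\Sph\setminus\{e_3\}\to[0,1]$ which equals $1$ on $\Gamma$ and whose relatively closed support $\Sigma$ lies in $O$.

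For integers $k\ge\theta_0-1$, the set
\[
C_k=\{P\in\Sph:\Phi(P,\tau)\ge0\text{ for some }\tau\in[\theta_0,k+1]\}
\]
is compact and misses $e_3$. So $\Sigma\cap C_k$ is a compact subset of $O$, and there is $\eta_k>0$ such that
\[
\Phi(P,\vartheta(P)+s)\ge\eta_ks\qquad(P\in\Sigma\cap C_k,\ 0\le s\le\eta_k).
\]
Also $\Phi\ge-2$ everywhere. Choose a smooth $\mu_0>0$ with $-\mu_0'/\mu_0\ge\Lambda_k$ on $[k,\infty)$ for every $k$, where $\Lambda_k\ge1$ is so large that $\eta_k^3/8>2/\Lambda_k$.

Let $P\in\Sigma$ and $k\le\vartheta(P)\le k+1$. The integral of $\Phi\mu_0$ over $[\vartheta,\vartheta+\eta_k/2]$ is at least $\frac18\eta_k^3\,\mu_0(\vartheta+\eta_k/2)$. The integral of its negative part over $[\vartheta,\infty)$ is at most $2\Lambda_k^{-1}\mu_0(\vartheta+\eta_k/2)$. Hence
\begin{equation}\label{eq:pos}
\int_{\vartheta(P)}^\sigma\Phi(P,\tau)\mu_0(\tau)\,d\tau>0\qquad(P\in\Sigma,\ \sigma>\vartheta(P)).
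\end{equation}

\emph{Step 3: the datum.} Let $m_k$ be smooth and nonincreasing, equal to $1$ on $(-\infty,k]$ and to $0$ on $[k+1,\infty)$. Put
\[
\Psi_k(P,\theta)=\int_\theta^\infty\Phi(P,\tau)m_k(\tau)\mu_0(\tau)\,d\tau .
\]
Let $P\in\Sigma$. Integration by parts in \eqref{eq:pos} gives $\int_{\vartheta(P)}^\sigma\Phi\,m_k\mu_0\ge0$ for $\sigma\ge\vartheta(P)$. Since $\Phi(P,\cdot)<0$ before $\vartheta(P)$, it follows that
\[
\Psi_k(P,\vartheta(P))=\max_{\theta\ge\theta_0}\Psi_k(P,\theta)\ge0 .
\]
This value is positive if $k\ge\vartheta(P)$, and it is zero if $P\notin C_k$.

Outside $C_k$ we have $\Psi_k\le0$. So we can choose $b_k\in C^\infty(\Sph)$ which vanishes near $e_3$, is positive where $|P-e_3|\ge1/k$, and satisfies $b_k\ge\sup_\theta\Psi_k(\cdot,\theta)$. Then
\[
\varphi_k=\chi\,\Psi_k(\cdot,\vartheta(\cdot))+(1-\chi)b_k
\]
vanishes near $e_3$ and is smooth on $\Sph$. Moreover $\varphi_k(P)\ge\Psi_k(P,\theta)$ for all $P$ and $\theta$, with equality when $P=P^\pm(\theta)$ and $\theta\ge\theta_1$.

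Take summable numbers $\varepsilon_k>0$ so small that $\varphi=\sum\varepsilon_k\varphi_k$ converges in $C^\infty(\Sph)$. Let $\mu=\sum\varepsilon_km_k\mu_0$, which is positive, continuous and integrable. Then $\varphi(e_3)=0$, $\varphi>0$ elsewhere, and $\varphi(P)\ge\int_\theta^\infty\Phi(P,\cdot)\mu$.

\emph{Step 4: the curve.} Let $X(\theta)=-\int_\theta^\infty\nn\,\mu$ for $\theta\ge\theta_1$. By Step 3,
\[
\varphi(P)+P\cdot X(\theta)\ge-\int_\theta^\infty a\,\mu\qquad(P\in\Sph),
\]
with equality at $P^\pm(\theta)$. So $D^+U(X(\theta))$ contains $P^+(\theta)$, $P^-(\theta)$ and their midpoint $P^0(\theta)$. In particular $X(\theta)\in\Sing(U)$.

Reparametrize $X$ by $t=\int_{\theta_1}^\theta\mu/v$, which increases to a finite limit $t_*$. The resulting curve $\gamma$ has velocity $v\nn$, so by (iv) it satisfies the inclusion. It ends at $\gamma(t_*)=0$. There $e_3$ is the only minimizer in \eqref{eq:Hopf}, so $U$ is differentiable at $\gamma(t_*)$.
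\end{proof}

Proposition \ref{pro:2D}, Theorem \ref{thm:GC} and Lemma \ref{lem:torus} prove Main Result \ref{res:2}.

\subsection{Branching of the generalized gradient flow}

\begin{The}\label{thm:branch}
There are $K$ and $\varphi$ as in Lemma \ref{lem:torus}, with $n=4$, such that \eqref{eq:SC} for $H=K$ and $u=U$ has two distinct solutions starting at the origin.
\end{The}

The two curves will have a velocity that is $\frac12$-H\"older as a function of the energy defect, but of infinite variation. For a non-quadratic Hamiltonian, these oscillations can amplify a rotating separation by an infinite factor.

\begin{proof}
Identify $\R^2$ with $\mathbb C$, so that $a\cdot b=\operatorname{Re}(a\bar b)$. By Lemma \ref{lem:ext} there is a smooth function $L$ on $\R^2$, with bounded and uniformly positive Hessian, such that near $0$
\[
L(V)=\tfrac12|V|^2+\tfrac16\operatorname{Re}V^3,\qquad D^2L(V)\zeta=\zeta+\bar V\bar\zeta .
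\]
Let $L^*$ be its Legendre transform, and let $B(V,p)=L(V)+L^*(p)-p\cdot V$. Then $0\le B(V,p)\le C|p-DL(V)|^2$.

Points of $\R^4$ are written $(t,x,y)\in\R\times\R^2\times\R$. Momenta are $Q=(q,P)$, with $P=(p,\eta)\in\R^2\times\R$. Put $\mathcal H(P)=L^*(p)+\frac12\eta^2$. The function $\exp(q+\mathcal H(P))-1$ has Hessian $I$ at the origin. Let $K$ be an extension of its germ given by Lemma \ref{lem:ext}. Since $K(0)=0$ and $DK(0)\ne0$, we have $\min K<0$. Near $0$, $S$ is the graph $q=-\mathcal H(P)$.

\emph{Step 1: the curves.} For $\lambda\in(0,\lambda_0]$, with $\lambda_0$ small, define
\[
t=e^{-1/\lambda},\qquad\alpha=-\lambda^{-6},\qquad V=\lambda^4(\sin3\alpha+3i\cos3\alpha)e^{i\alpha},\qquad z=\exp\bigl(-\tfrac32\lambda^{-2}+i\alpha\bigr).
\]
Primes denote derivatives in $\lambda$. Set
\[
\pi=DL(V),\qquad G=D^2L(V),\qquad\tau=\pi'\cdot z,\qquad\xi=\frac{z'+\tau V'}{t'},\qquad\varepsilon=\frac{|z|}t .
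\]
Call a smooth function of $\lambda$ \emph{tame} if it and each of its derivatives is bounded by some power of $1/\lambda$. Write $\TT(m)$ for $m$ times a tame function. Functions in $\TT(t)$ or $\TT(\varepsilon)$ vanish to infinite order at $0$. The classes $\TT(t\varepsilon^k)$, $k\ge0$, are stable under differentiation and under integration from $0$. We have $t'=\lambda^{-2}t$, $\ z,\tau=\TT(t\varepsilon)$, and $\xi=\TT(\varepsilon)$.

The $\alpha$-derivative of $(\sin3\alpha+3i\cos3\alpha)e^{i\alpha}$ is $-8i\sin(3\alpha)e^{i\alpha}$, which is orthogonal to $z$. Thus $V'\cdot z=O(\lambda^3)|z|$. Since $V=O(\lambda^4)$, $V'=O(\lambda^{-3})$ and $\pi'=GV'=V'+\bar V\bar V'$, we get $\tau=O(\lambda)|z|$. Next, $z'=(3\lambda^{-3}+6i\lambda^{-7})z$, so
\[
Gz'\cdot z=|z|^2\bigl(3\lambda^{-3}-6\lambda^{-3}(\sin^23\alpha+3\cos^23\alpha)+O(\lambda)\bigr).
\]
Consequently, for $\lambda_0$ small,
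\begin{equation}\label{eq:sign}
G\xi\cdot z=\frac{Gz'\cdot z+\tau^2}{t'}\le-2\lambda^{-1}t\varepsilon^2,\qquad|G\xi|\sim6\lambda^{-5}\varepsilon .
\end{equation}

Define $Y^\pm=(t^\pm,x^\pm,0)$ by
\[
t^\pm=t\pm\tau,\qquad x^\pm=\int_0^\lambda Vt'\ \pm(z+\tau V).
\]
Both curves tend to the origin as $\lambda\to0$, and $Y^+(\lambda)\ne Y^-(\lambda)$ for $\lambda>0$ because $z\ne0$. With $a=\tau'/t'=\TT(\varepsilon)$, we have $(t^\pm)'=(1\pm a)t'\in[t'/2,2t']$ and
\[
V^\pm:=\frac{(x^\pm)'}{(t^\pm)'}=V\pm\frac{\xi}{1\pm a},\qquad\pi^\pm:=DL(V^\pm)=\pi\pm G\xi+\TT(\varepsilon^2).
\]

The bounds on $V$ and $V'$ give $|V(\lambda)-V(s)|^2\le C\lambda|\lambda-s|$ for $s<\lambda$, as one sees by treating $s\ge\lambda/2$ and $s<\lambda/2$ separately. The functions $V^\pm-V$ are Lipschitz, so $V^\pm$ satisfies the same bound. Hence, for $\lambda_0$ small and $s,\lambda\in(0,\lambda_0]$,
\begin{equation}\label{eq:B}
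B(V^\pm(s),p)\le\tfrac12|s-\lambda|+C|p-\pi^\pm(\lambda)|^2 .
\end{equation}

Finally, let $g^\pm(\lambda)=\int_0^\lambda(L(V^\pm(s))-s)(t^\pm)'(s)\,ds$, and for $\sigma\in[0,\lambda_0]$ let
\begin{equation}\label{eq:Psi}
\begin{aligned}
\Psi^\pm(P,\sigma)&=g^\pm(\sigma)-p\cdot x^\pm(\sigma)+t^\pm(\sigma)\mathcal H(P)\\
&=\int_0^\sigma\bigl(\tfrac12\eta^2+B(V^\pm(s),p)-s\bigr)(t^\pm)'(s)\,ds .
\end{aligned}
\end{equation}
In Steps 2 and 3 we construct a smooth function $\varphi(P)$ near $P=0$ such that
\begin{equation}\label{eq:goal}
\begin{gathered}
\varphi(P)\ge\Psi^\pm(P,\sigma)\quad\text{for all }\sigma\in[0,\lambda_0],\\
\text{with equality if }\tfrac12\eta^2=\sigma\text{ and }p=\pi^\pm(\sigma).
\end{gathered}
\end{equation}
In these two steps $P$ is small and $\lambda=\frac12\eta^2$. Functions of the parameter are evaluated at this $\lambda$ unless another argument is shown.

\emph{Step 2: comparison of the two curves.} The odd part of $(a,\xi)\mapsto(1+a)L(V+\xi/(1+a))$ is $aL(V)+\pi\cdot\xi$ up to terms of third order. Using $\tau=\pi'\cdot z$, we find
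\begin{align*}
(g^+-g^-)'&=2(L(V)-\lambda)\tau'+2\pi\cdot(z'+\tau V')+\TT(t\varepsilon^3)\\
&=2\bigl(\pi\cdot z+\tau(L(V)-\lambda)\bigr)'+\TT(t\varepsilon^3).
\end{align*}
Integrating and inserting the result in \eqref{eq:Psi} gives
\begin{equation}\label{eq:diff}
\Psi^+(P,\lambda)-\Psi^-(P,\lambda)=-2(p-\pi)\cdot z+2\tau B(V,p)+\TT(t\varepsilon^3),
\end{equation}
with a remainder independent of $p$. Let $\pm Z_\pm$ be the value of \eqref{eq:diff} at $p=\pi^\pm$. Since $B(V,\pi^\pm)=\TT(\varepsilon^2)$, \eqref{eq:sign} gives
\[
Z_\pm=-2G\xi\cdot z+\TT(t\varepsilon^3)\ge3\lambda^{-1}t\varepsilon^2 .
\]
Put
\[
Z_0=t\varepsilon^2,\qquad\beta^\mp=\frac{Z_\pm-Z_0}{|\pi^+-\pi^-|^2}.
\]
The denominator is $\TT(\varepsilon^2)$ and is asymptotic to $144\lambda^{-10}\varepsilon^2$. Therefore
\begin{equation}\label{eq:beta}
\beta^\pm=\TT(t),\qquad\beta^+-\beta^-=\TT(t\varepsilon),\qquad\beta^\pm\ge\lambda^9t/100 .
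\end{equation}
For $\eta\neq0$ define
\[
f^\pm(P)=\Psi^\pm(P,\lambda)+\beta^\pm|p-\pi^\pm|^2,\qquad Z=f^+-f^-,\qquad\varphi_1=\frac{f^++f^-}2+\frac{Z^2+Z_0^2}{4Z_0}.
\]
Then $\varphi_1\ge\max\{f^+,f^-\}$. At $p=\pi^\pm$ the choice of $\beta^\mp$ gives $Z=\pm Z_0$, and hence $\varphi_1=f^\pm=\Psi^\pm(P,\lambda)$ there.

The functions $f^\pm$ are finite sums of fixed smooth functions of $p$ with coefficients $\TT(t)$. By \eqref{eq:diff} and \eqref{eq:beta}, $Z$ is such a sum with coefficients $\TT(t\varepsilon)$. So $\varphi_1$ is such a sum with coefficients $\TT(t)$. It therefore extends smoothly to $\eta=0$ and vanishes there to infinite order.

\emph{Step 3: the datum.} Suppose $|p-\pi|\le2\lambda^6$, and let $d_\pm=|p-\pi^\pm|\le3\lambda^6$. The first factor of the integrand in \eqref{eq:Psi} is nonnegative for $s\le\lambda$. By \eqref{eq:B}, it is at most $Cd_\pm^2-\frac12(s-\lambda)$ for $s\ge\lambda$. Moreover $t'(s)\le Ct'(\lambda)$ for $\lambda\le s\le\lambda+2Cd_\pm^2$. Hence, for all $\sigma\in[0,\lambda_0]$,
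\[
\Psi^\pm(P,\sigma)-\Psi^\pm(P,\lambda)\le Ct'd_\pm^4\le C\lambda^{10}t\,d_\pm^2\le\beta^\pm d_\pm^2 ,
\]
where we used \eqref{eq:beta} and the smallness of $\lambda$. Thus $\Psi^\pm(P,\sigma)\le\varphi_1(P)$ in this region.

For any small $P$, we have $B(V^\pm(s),p)\le C|p|^2+Cs^8$. So the same factor is at most $C|P|^2-s/2$, and for a suitable $C_1$
\[
\Psi^\pm(P,\sigma)\le C|P|^2\,t^\pm(2C|P|^2)\le\exp\Bigl(-\frac1{C_1|P|^2}\Bigr)=:\varphi_0(P).
\]

Let $\chi_1\colon[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi(P)=\chi_1(|p-\pi|/\lambda^6)$ for $\eta\ne0$, and $\chi=0$ for $\eta=0$. On the support of $\chi$ we have $p=O(\lambda^4)$, so $|P|$ and $|\eta|$ are comparable there. Hence $\chi$ is smooth for $P\ne0$, and each of its derivatives is bounded by a power of $1/|P|$. As $\varphi_0$ and $\varphi_1$ vanish to infinite order at $0$, the function
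\[
\varphi=\chi\varphi_1+(1-\chi)\varphi_0
\]
is smooth near $0$. It satisfies \eqref{eq:goal}, because $\chi=1$ at $p=\pi^\pm$.

\emph{Step 4: conclusion.} Regard $\varphi$ as a function on $S$ near $0$, where $q=-\mathcal H(P)$. Extend it smoothly to $S$ by patching it with a large constant. By \eqref{eq:Psi} and \eqref{eq:goal},
\[
\varphi(Q)+Q\cdot Y^\pm(\lambda)\ge g^\pm(\lambda)\qquad(Q\in S,\ 0\le\lambda\le\lambda_0).
\]
For small $\lambda$, equality holds at the two points of $S$ near $0$ with $p=\pi^\pm(\lambda)$ and $\eta^2=2\lambda$. Their midpoint
\[
Q^\pm(\lambda)=\bigl(-L^*(\pi^\pm)-\lambda,\ \pi^\pm,\ 0\bigr)
\]
therefore lies in $D^+U(Y^\pm(\lambda))$. It satisfies
\[
K(Q^\pm)=e^{-\lambda}-1,\qquad DK(Q^\pm)=e^{-\lambda}(1,V^\pm,0).
\]

Let $\gamma^\pm$ be the curve $Y^\pm$ parametrized by $\int_0^\lambda e^s(t^\pm)'(s)\,ds$. Then $\gamma^\pm(0)=0$ and $\dot\gamma^\pm=DK(Q^\pm)$. By Lemma \ref{lem:chain}, at almost every time $DK(Q^\pm)\cdot(Q-Q^\pm)=0$ for all $Q\in D^+U(\gamma^\pm)$. By convexity, $Q^\pm$ minimizes $K$ on $D^+U(\gamma^\pm)$. So both curves solve \eqref{eq:SC}, and $E(\gamma^\pm)=1-e^{-\lambda}$ almost everywhere.

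If $\gamma^+$ and $\gamma^-$ agreed on an initial interval, they would have the same value of $E$, hence of $\lambda$, at almost every time in it. This is impossible, since $Y^+(\lambda)\ne Y^-(\lambda)$ for $\lambda>0$.
\end{proof}

Theorem \ref{thm:branch} and Lemma \ref{lem:torus} prove Main Result \ref{res:3}.

\end{document}
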